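# Rigidity of Anosov affine connections and thermostats on surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an affine connection on a closed surface with Anosov geodesic flow is determined, up to projective equivalence, by the smooth orbit equivalence class of that flow. This classifies Anosov Gaussian thermostats up to smooth orbit equivalence, with no curvature assumption. For Anosov magnetic flows, exactly one further real invariant is needed. We also prove that smooth solutions of transport equations with finite-degree source, twisted by any connection and Higgs field, have finite degree. The main new fact is that the Anosov property makes the twistor space strongly pseudoconvex, with bounded geometry at infinity.

## 1. Introduction

Surfaces are closed, connected and oriented, and smooth means $C^\infty$. Let $\pi:SM\to M$ be the unit tangent bundle of $(M,g)$, with geodesic field $X$, vertical field $V$, and $H=[V,X]$. Unit tangent bundles of different metrics are identified by rescaling. A function $u$ on $SM$ has Fourier modes $u_k$, with $Vu_k=iku_k$. It has *degree* $\le n$ if $u_k=0$ for $|k|>n$.

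A *thermostat* $(g,\lambda)$ is the flow $F^t$ of $F=X+\lambda V$, where $\lambda\in C^\infty(SM,\mathbb R)$. Its orbits project to the curves of geodesic curvature $\lambda$. We call it

- *magnetic* if $\lambda$ has degree $0$;
- *Gaussian*, written $(g,\theta)$, if $\lambda(x,v)=\theta_x(v)$ for a 1-form $\theta$;
- *projective* if $\lambda$ is odd in $v$ and has degree $\le3$.

The geodesics of an affine connection $\nabla=\nabla^g+S$ have geodesic curvature $-g(S(v,v),Jv)$. So projective thermostats are exactly the geodesic flows of affine connections, parametrized by $g$-arclength. We call $\nabla$ *Anosov* if this flow is Anosov, which does not depend on $g$. This open class contains Anosov metrics, Anosov Gaussian thermostats and convex projective structures in genus $\ge2$ [MP].

Orbit equivalences map oriented orbits to oriented orbits. A *slide* of an orbit equivalence $\phi$ is an orbit equivalence $p\mapsto\tilde F^{\tau(p)}(\phi(p))$ with $\tau$ smooth.

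### Previous results

Marked length spectrum rigidity for surfaces is due to Otal and Croke in negative curvature [Ot, Cr], and to Guillarmou, Lefeuvre and Paternain for Anosov metrics [GLP].

Echevarría Cuesta [EC] asked what a smooth orbit equivalence says about two Anosov thermostats. He proved that it determines the conformal class for magnetic flows, and for Gaussian thermostats of negative thermostat curvature. He obtained a relation between the 1-forms when $\star\theta$ is closed, and showed that his method breaks down in degree $\ge2$.

Anosov magnetic systems are determined by their marked length spectrum, area and flux [ADMT]. For the marked action spectrum of exact systems, local and conformal rigidity are known [BMR]. Mettler [Me] showed that in genus $\ge 2$ a Weyl structure is determined by its geodesics as curves in $M$. Bohr, Monard and Paternain [BMP] proved rigidity of biholomorphisms between twistor spaces of Anosov metrics, and raised the problem of which orbit equivalences extend holomorphically.

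Untwisted tensor tomography is known in all degrees for Anosov metrics [Gu], and in low degrees for Anosov thermostats and magnetic flows [DP, Ai]. With general connections and Higgs fields, the finite degree results that I know require negative curvature [GPSU, PS, AR].

### New results

**Theorem A.** *Let $\phi$ be a smooth orbit equivalence between the geodesic flows of Anosov affine connections $\nabla$ on $M$ and $\tilde\nabla$ on $\tilde M$. Then there is a diffeomorphism $\psi:M\to\tilde M$ taking the unparametrized geodesics of $\nabla$ to those of $\tilde\nabla$, and $v\mapsto d\psi(v)/|d\psi(v)|$ is a slide of $\phi$.*

*If the flows are Gaussian thermostats, and $\tilde M$ is oriented so that $\psi$ preserves orientation, then for some $f\in C^\infty(M)$*
$$\psi^*\tilde g=e^{2f}g,\qquad \psi^*\tilde\theta=\theta+\star df .$$

Conversely, these relations give a smooth orbit equivalence. So this answers the question of [EC] completely for Gaussian thermostats. The case $\theta=\tilde\theta=0$ gives a new proof of the theorem of [GLP], since Anosov metrics with the same marked length spectrum have smoothly conjugate flows.

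Combining Theorem A with the preprint [GLR] gives rigidity from periodic data. A flow is *dissipative* if it has no absolutely continuous invariant probability measure.

**Corollary B.**

1. *Suppose two Anosov affine connections on $M$ have closed geodesics with the same unstable multiplier in each nontrivial free homotopy class. Then they are projectively equivalent by a diffeomorphism isotopic to the identity.*
2. *Two dissipative Anosov Gaussian thermostats with the same marked length spectrum are isometric, unless the conjugacy between them exchanges the forward and backward SRB measures. Up to isometry, at most two such thermostats share a marked length spectrum.*

For a magnetic system put $B=\int_M\lambda\,dA$ and $\mathfrak b=B/\sqrt{\operatorname{Area}}$. The number $\mathfrak b$ is invariant under the scaling $(g,\lambda)\mapsto(r^2g,\lambda/r)$, which does not change the orbits.

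**Theorem C.** *Let two Anosov thermostats of degree $\le1$ on $M$ be smoothly orbit equivalent by a map homotopic to the identity.*

1. *Their metrics are conformal via a diffeomorphism isotopic to the identity.*
2. *If both are magnetic, they agree up to scaling and such a diffeomorphism if and only if $\mathfrak b=\tilde{\mathfrak b}$.*

*Moreover, every Anosov magnetic system lies on a smooth curve of smoothly orbit equivalent magnetic systems along which $\mathfrak b$ strictly increases.*

**Theorem D.** *Let $(g,\lambda)$ be an Anosov thermostat of degree $\le1$. Let $E\to M$ be a complex vector bundle with any connection $\nabla$ and any endomorphism $\Psi$. If $u\in C^\infty(SM,\pi^*E)$ and $f=(\nabla_F+\Psi)u$ has finite degree, then $u$ has finite degree.*

*In the scalar case, if $(F+\mathsf a)u=f$ with $\deg\mathsf a\le1$ and $\deg f\le n$, then $\deg u\le\max(n-1,0)$.*

The case $\mathsf a=V\lambda$, $n=1$ is the statement for which [EC] needed negative curvature.

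Say that a thermostat has *type* $q=1$ if $\deg\lambda\le2$, and *type* $q=2$ if it is projective. Each type has a twistor space $Z$, a complex surface that is the interior of a closed disc bundle $\overline Z$ over $M$ (§3). Its boundary is $SM$ for $q=1$ and $SM/\pm1$ for $q=2$.

**Theorem E.** *The twistor space of an Anosov thermostat of either type is strongly pseudoconvex (1-convex). Let $\phi$ be a smooth orbit equivalence between two Anosov thermostats of the same type. After possibly reversing the orientation of $\tilde M$, a slide of $\phi$ induces the boundary value of a diffeomorphism $\overline Z\to\overline{\tilde Z}$ that is biholomorphic in the interior. No reversal is needed if $\phi$ is homotopic to the identity.*

The twistor spaces, and the view of points as holomorphic discs, come from [LM, BP1, BP2]. The algebra of holomorphic functions of polynomial growth was studied in [BLP]. For a hyperbolic metric and $q=1$, $Z$ is a quotient of the bidisc, whose pseudoconvexity is classical [DO].

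## 2. Dynamical preliminaries

We use two known facts about an Anosov thermostat.

**(F1)** We have $\chi(M)<0$, and the flow is orbit equivalent to the geodesic flow of a hyperbolic metric by a homeomorphism homotopic to the identity ([Gh]; see also [EC, §1]).

**(F2)** The field $V$ is nowhere tangent to the weak stable or weak unstable bundle [DP, Lemma 4.1].

Let $\hat M$ be the universal cover. By (F1), the lifted flow on $S\hat M$ is free and proper, and its orbit space is an open annulus.

Put $W=[V,F]=H+(V\lambda)V$. Define smooth functions $a,b$ and an operator $\mathcal J$ by
$$[F,W]=aW+bV \pmod F,\qquad \mathcal J=F^2-aF+b .$$
In the normal bundle $T(SM)/\mathbb RF$, split $V=V^s+V^u$ into stable and unstable parts. Both are nonzero by (F2). Let $Q_p$ be the open quadrant they span at $p$, and put $V_p(t)=dF^{-t}V(F^tp)$. Then $V_p'=-dF^{-t}W$, so along the orbit
$$V_p''-aV_p'+bV_p=0. \tag{2.1}$$

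**Lemma 2.1.** *The map $t\mapsto\mathbb R_{>0}V_p(t)$ is a diffeomorphism from $\mathbb R$ onto the set of rays in $Q_p$. The frame $(F,V^u,V^s)$ has the orientation of $(X,H,V)$. There is a smooth function $m>0$ on $SM$ with $\mathcal Jm<0$, and $m$ can be taken even if $\lambda$ is odd.*

*Proof.* Write $V_p(t)=y_+(p,t)V^s+y_-(p,t)V^u$. The $y_\pm$ are positive continuous multiplicative cocycles and solve (2.1). The function $y_\pm$ grows uniformly exponentially as $t\to\pm\infty$.

Let $r_\pm=\partial_ty_\pm(\cdot,0)$, so that $-W=r_+V^s+r_-V^u$. Independence of $V$ and $W$ gives $r_+\ne r_-$. Since $y_+/y_-\to\infty$ as $t\to\infty$, we have $r_+>r_-$. This proves the first assertion. It also proves the second, because $(F,V,-W)$ is positively oriented.

Set
$$m_0(p)=\int_{-\infty}^0\frac{ds}{y_-(p,s)}+\int_0^\infty\frac{ds}{y_+(p,s)} .$$
Along an orbit, $m_0(F^tp)=y_-(t)\int_{-\infty}^ty_-^{-1}+y_+(t)\int_t^\infty y_+^{-1}$. Thus $m_0,Fm_0,F^2m_0$ are continuous, and $\mathcal Jm_0=r_--r_+<0$.

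Convolve $m_0$ along the flow with a narrow bump function. Then replace $m_0$ inside the convolution by a smooth uniform approximation. Both steps change the function and its first two $F$-derivatives arbitrarily little. This gives $m$.

If $\lambda$ is odd, the flip $\iota(x,v)=(x,-v)$ reverses $F$ and preserves $V$. It therefore commutes with $\mathcal J$, and we may use $m+m\circ\iota$. ∎

**Lemma 2.2.** *Let $c$ be a closed curve in $S\hat M$, homotopic to $d$ times the fibre, with $c'\in\mathbb R_{>0}V+\mathbb RF$. Suppose $\pi\circ c$ avoids $y\in\hat M$ and winds $n$ times around it. Then $n\le d$. If $n=d$, then $c$ meets no orbit through the fibre $S_y$.*

*Proof.* Consider the maps $T_y\hat M\to\hat M$ given by $tv\mapsto\pi F^{\pm t}(v)$, for $|v|=1$ and $t\ge0$. They are $C^1$, with differential $\pm\mathrm{Id}$ at $0$. They are local diffeomorphisms elsewhere, since $V_p(t)$ is not parallel to $V_p(0)$ for $t\ne0$. They are proper by (F1), hence homeomorphisms.

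So the forward and backward flow-outs of $S_y$ are graphs of unit vector fields $R^\pm$ on $\hat M\setminus\{y\}$, each of index one at $y$. The angle from $R^\pm$ to $c$ is a circle-valued function of degree $d-n$. Its derivative is positive at each zero, because $F$ is tangent to the flow-outs. It therefore has exactly $d-n$ zeros. ∎

A diffeomorphism $\phi:SM\to S\tilde M$ preserves the centre of the fundamental group, so it preserves the fibre class up to sign. From now on, orient $\tilde M$ so that the sign is $+$. Reversing the orientation and the sign of $\tilde\lambda$ does not change the flow. The Euler class is then preserved, so the induced isomorphism of surface groups has degree one. Hence $\phi$ preserves orientation.

**Lemma 2.3.** *A smooth orbit equivalence $\phi$ has a slide $\phi_1$ with*
$$d\phi_1(V)\in\mathbb R_{>0}\tilde V+\mathbb R\tilde F. \tag{2.2}$$
*If $\lambda$ and $\tilde\lambda$ are odd, then $\phi_1\circ\iota=\tilde\iota\circ\phi_1$.*

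*Proof.* On normal bundles, $d\phi$ preserves the stable line, the unstable line and the orientation. So $d\phi(Q_p)=\pm\tilde Q_{\phi(p)}$, with a constant sign. By Lemma 2.1 there is a unique smooth $\tau$ with $\pm d\phi_p(V)\in\mathbb R_{>0}\tilde V_{\phi(p)}(\tau(p))$.

Put $\phi_1(p)=\tilde F^{\tau(p)}\phi(p)$. Along each orbit, $\phi_1$ matches the two parametrizations of rays in Lemma 2.1, so it has positive derivative. It is thus a local diffeomorphism homotopic to $\phi$, hence a diffeomorphism.

If the sign were $-$, the reversed image of a fibre would satisfy the hypothesis of Lemma 2.2 with $d=-1$. A distant point has $n=0$, which is a contradiction. This proves (2.2).

In the odd case, $\phi_1^{-1}\tilde\iota\phi_1\iota$ is a self orbit equivalence homotopic to the identity. It has a lift to $S\hat M$ at bounded distance from the identity. An oriented hyperbolic geodesic is determined by its endpoints, so by (F1) this lift preserves every orbit. Write it as $p\mapsto F^{T(p)}p$. It satisfies (2.2), so $V_p(T(p))$ is parallel to $V_p(0)$. Hence $T=0$. ∎

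## 3. The twistor space

### Definition

Let $\overline Z$ be the closed unit disc bundle of the complex line bundle $(TM)^{\otimes q}$. Parametrize the complement of the zero section by $e^{-q\varepsilon}v^{\otimes q}$, with $v\in SM$ and $\varepsilon\ge0$. Put
$$\lambda_\varepsilon=\sum_ke^{-k\varepsilon}\lambda_k,\qquad F_\varepsilon=\cosh\varepsilon\,X+i\sinh\varepsilon\,H+\lambda_\varepsilon V,\qquad T^{0,1}=\operatorname{span}(F_\varepsilon,\ V+i\partial_\varepsilon).$$
As formal power series in $\varepsilon$,
$$F_\varepsilon=e^{i\varepsilon V}Fe^{-i\varepsilon V}=F+i\varepsilon W+O(\varepsilon^2). \tag{3.1}$$

Take isothermal coordinates $g=e^{2\sigma}|dz|^2$ with fibre angle $\vartheta$. Let $\mu=e^{i\vartheta-\varepsilon}$ and $w=\mu^q$. Then $T^{0,1}$ is spanned by $\partial_{\bar w}$ and
$$\Xi=\partial_{\bar z}+\mu^2\partial_z+qw\,(\sigma_{\bar z}-\mu^2\sigma_z+ie^\sigma\mu\lambda_\varepsilon)\,\partial_w ,$$
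because $\Xi=e^\sigma\mu F_\varepsilon$ modulo $\partial_{\bar w}$.

For either type, the coefficients of $\Xi$ are polynomials in $w$. So $T^{0,1}$ extends across $w=0$ and defines an integrable complex structure on $Z=\{|w|<1\}$. The fibres are holomorphic discs. If $\deg\lambda\le1$, the zero section is a complex curve, with the complex structure of $g$.

The form $dz-\mu^2d\bar z$ has type $(1,0)$. Hence a holomorphic curve $\tau\mapsto(z(\tau),w(\tau))$ satisfies
$$z_{\bar\tau}=\mu^2\,\overline{z_\tau},\qquad \operatorname{Jac}(z)=(1-|\mu|^4)\,|z_\tau|^2 . \tag{3.2}$$

### Pseudoconvexity

Let $m$ be as in Lemma 2.1, even if $q=2$, and put $\rho=-\log(\varepsilon m)$.

**Proposition 3.1.** *The function $\rho$ is strictly plurisubharmonic near $\partial\overline Z$. Every point $p$ near the boundary is the centre of a holomorphic chart onto the unit ball $\mathbb B_1\subset\mathbb C^2$ in which, uniformly in $p$:*

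- *$\varepsilon$ is comparable to $\varepsilon(p)$;*
- *$\rho-\rho(p)$ is bounded in $C^\infty$;*
- *$i\partial\bar\partial\rho$ is comparable to the Euclidean form.*

*Derivatives in these charts and derivatives on $\overline Z$ control each other up to powers of $\varepsilon$.*

We call these the *uniform charts*.

*Proof.* Use finitely many flow boxes $(t,x)\in\mathbb R\times\mathbb R^2$ with $F=\partial_t$. Let $y=Vx\in\mathbb R^2$ and $y'=\partial_ty$. Then $Wx=-y'$, the vectors $y,y'$ are independent, and $y$ solves (2.1).

Around $p=(t_0,x_0,\varepsilon_0)$, rescale by
$$(t,\xi,s)\longmapsto(t_0+t,\ x_0+\varepsilon_0\xi,\ \varepsilon_0s),$$
with $(t,\xi,s)$ in a fixed small neighbourhood of $(0,0,1)$. By (3.1), the pullbacks of $F_\varepsilon$, of $\varepsilon_0(V+i\partial_\varepsilon)$ and of $\rho+\log\varepsilon_0$ depend smoothly on $(t_0,x_0,\varepsilon_0)$ up to $\varepsilon_0=0$. At $\varepsilon_0=0$ they are
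$$\partial_t-is\,y'(t)\cdot\partial_\xi,\qquad y(t)\cdot\partial_\xi+i\partial_s,\qquad-\log(s\,m(t)),$$
where $y$ and $m$ are evaluated at $(t_0+t,x_0)$.

Both limiting vector fields annihilate $\zeta=\xi+is\,y(t)\in\mathbb C^2$. Since $y,y'$ are independent, $\zeta$ is a coordinate system. So the limit is a complex structure with holomorphic coordinates $\zeta$.

The limiting function is $-\log\ell(\operatorname{Im}\zeta)$, where $\ell$ is defined by $\ell(s\,y(t))=s\,m(t)$. By homogeneity, $\operatorname{Hess}\ell(y,\cdot)=0$. Differentiating $\ell(y(t))=m(t)$ twice and using (2.1) gives
$$\operatorname{Hess}\ell(y',y')=m''-am'+bm=\mathcal Jm<0 .$$
Since $d\ell(y)=m>0$, the form
$$\operatorname{Hess}(-\log\ell)=\ell^{-2}\,d\ell\otimes d\ell-\ell^{-1}\operatorname{Hess}\ell$$
is positive definite. Thus the limiting function is strictly plurisubharmonic.

The proposition now follows from compactness of the parameter set and the Newlander–Nirenberg theorem with parameters [NW]. ∎

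So $Z$ is 1-convex. By Grauert's theory [Gr], it has a Remmert reduction $r:Z\to Z_0\subset\mathbb C^n$. Here $Z_0$ is a normal Stein surface, and $r$ is proper, contracts the union $A$ of the compact curves, and is biholomorphic elsewhere.

**Lemma 3.2.** *Either $A$ is empty, or it is a single smooth curve of genus $\ge2$ with $A^2<0$. In particular, $Z$ is the minimal resolution of $Z_0$. If $\deg\lambda\le1$, then $A$ is the zero section.*

*Proof.* Write $\chi=\chi(M)$. The group $H_2(Z)$ is generated by $[M]$, with $[M]^2=q\chi$ and $c_1(Z)[M]=(1+q)\chi$. An irreducible compact curve meets some fibre, so by positivity of intersections its class is $d[M]$ with $d\ge1$. Two distinct such curves would have negative intersection number, so there is at most one.

Let $g_A$ and $p_A$ be its geometric and arithmetic genus. Its normalization maps to $M$ with degree $d$. Kneser's inequality and adjunction give
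$$d|\chi|\le2g_A-2\le2p_A-2=d|\chi|(1+q-qd).$$
Hence $d=1$ and equality holds throughout. ∎

**Lemma 3.3.** *There is a smooth plurisubharmonic exhaustion $P$ of $Z$ that equals $\rho+\mathrm{const}$ near the boundary. The bundle $L=\mathcal O(-A)$ has a metric whose curvature $\varpi$ is a complete Kähler form, and for which $|1|_L^2=ce^{-C\rho}$ near the boundary, with constants $c,C>0$.*

*Proof.* Choose a large $c_0$. Let $G$ be a smooth convex function that vanishes on $(-\infty,c_0]$, has $G'>0$ beyond $c_0$, and has $G'=1$ beyond $c_0+1$. Extend $G(\rho)$ by zero away from the boundary. Let $\kappa$ be a compactly supported cutoff equal to one outside the collar $\{\rho>c_0+1\}$. For small $\delta>0$, the function $P=G(\rho)+\delta\kappa|r|^2$ is plurisubharmonic, and strictly so off $A$. If $A$ is empty, use the metric $e^{-P}$.

Otherwise, let $s_A$ be the canonical section of $\mathcal O(A)$. Since $A^2<0$, this bundle has a metric whose curvature is negative on $TA$, with $|s_A|=1$ outside a compact set. At points of $A$, the form $i\partial\bar\partial|s_A|^2$ is semipositive with kernel $TA$.

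Multiply the dual metric on $L$ by $\exp(-C_1|s_A|^2-C_2P)$. Taking $C_1$ large makes the curvature positive near $A$. Taking $C_2$ large then makes it positive everywhere. Completeness follows from the uniform charts. ∎

By Proposition 3.1, $\varpi$ has bounded curvature, and its volume form grows polynomially in $1/\varepsilon$. All integrals over $Z$ use this volume form.

## 4. Solving $\bar\partial$

In growth estimates, $\varepsilon$ means $\min(\varepsilon,1)$. Let $\mathcal A(Z)$ be the algebra of holomorphic functions $h$ such that $\|h\|_N=\sup\varepsilon^N|h|$ is finite for some $N$. The mean value inequality in the uniform charts gives
$$\|h\|_N^2\le C_N\int_Z|h|^2\varepsilon^{2N}. \tag{4.1}$$

Fix $k_1$ with $k_1\varpi+\operatorname{Ric}\varpi\ge\varpi$, and put $\mathcal L=L^{k_1}$. We regard sections of $\mathcal L$ as functions. Then $|v|_{\mathcal L}\ge c\,\varepsilon^{C}|v|$. Since $Z$ is Kähler and weakly pseudoconvex, two standard theorems apply.

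**(H) Hörmander's estimate** [De]. Let $\varphi$ be plurisubharmonic, and let $f$ be a $\bar\partial$-closed $\mathcal L$-valued $(0,1)$-form with $\int|f|^2_{\mathcal L}e^{-\varphi}<\infty$. Then $f=\bar\partial v$ with $\int|v|_{\mathcal L}^2e^{-\varphi}\le\int|f|_{\mathcal L}^2e^{-\varphi}$.

**(S) Skoda's division theorem** [Sk, De]. Let $G=(G_1,G_2)\not\equiv0$ be holomorphic and let $N\ge0$. Let $f$ be a holomorphic section of $\mathcal L$ with $\int|f|_{\mathcal L}^2|G|^{-6}e^{-NP}<\infty$. Then $f=G_1f_1+G_2f_2$, with $f_j$ holomorphic and $\int|f_j|_{\mathcal L}^2|G|^{-4}e^{-NP}<\infty$.

If $G_1,G_2\in\mathcal A(Z)$ in (S), then $f_1,f_2\in\mathcal A(Z)$ by (4.1).

We also need rapidly decaying solutions. Call an object *flat* if it is smooth up to $\partial\overline Z$ and vanishes there to infinite order.

**Lemma 4.1.** *Let $\mathcal E$ be the pullback to $Z$ of a Hermitian bundle on $M$. Give it a holomorphic structure whose coefficients, in pulled-back frames, are uniformly bounded in $C^\infty$ in the uniform charts.*

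*For all large $k$, every smooth, flat, $\bar\partial$-closed $(0,1)$-form $f$ with values in $\mathcal E(kA)$ equals $\bar\partial v$ for a smooth flat section $v$. Near the boundary, each bound $|\partial^jv|\le C\varepsilon^N$ is controlled by finitely many such bounds for $f$ on $Z$.*

*Proof.* Give $\mathcal E(kA)=\mathcal E\otimes L^{-k}$ the additional weight $e^{NP}$, with $N\ge0$. Its curvature is $i\Theta(\mathcal E)-k\varpi-Ni\partial\bar\partial P$, and $\Theta(\mathcal E)$ is bounded.

Consider the Bochner–Kodaira–Nakano inequality on a complex surface. A scalar curvature form with eigenvalues $\gamma_1,\gamma_2$ contributes $-\gamma_1-\gamma_2$ on sections. On $(0,1)$-forms it contributes an operator with eigenvalues $-\gamma_2,-\gamma_1$. So for large $k$, independently of $N$,
$$\|\bar\partial u\|^2+\|\bar\partial^*u\|^2\ge\|u\|^2$$
for compactly supported forms of type $(0,0)$ or $(0,1)$. By completeness, this holds on the full domains of the operators.

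For each $N$ there is therefore a unique $L^2$ solution of $\bar\partial v=f$, and $\|v\|\le\|f\|$. Uniqueness for $N=0$ shows that $v$ does not depend on $N$. Interior elliptic estimates in the uniform charts give flatness and the stated bounds. ∎

## 5. Proof of Theorem E

Pseudoconvexity was proved in §3. Replace $\phi$ by the slide of Lemma 2.3. It induces a diffeomorphism between the boundaries of the twistor spaces.

**Step 1: an extension holomorphic to infinite order.** Let $\tilde x$ be the transverse coordinates of a flow box for $\tilde F$, and let $x=\tilde x\circ\phi$. Choose smooth $\mathbb C^2$-valued functions $\zeta$ and $\tilde\zeta$ whose Taylor series at the boundary are $e^{i\varepsilon V}x$ and $e^{i\tilde\varepsilon\tilde V}\tilde x$. By (3.1), $\bar\partial\zeta$ and $\bar\partial\tilde\zeta$ are flat.

We have $\zeta=x+i\varepsilon y+O(\varepsilon^2)$, and $y,y'$ are independent. Hence
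$$\Pi=\big(\operatorname{Re}\zeta,\ \operatorname{Im}\zeta/|\operatorname{Im}\zeta|,\ |\operatorname{Im}\zeta|\big)$$
is a local diffeomorphism, up to the boundary, into $\mathbb R^2\times S^1\times[0,\infty)$. The same holds for $\tilde\Pi$. By (2.2), $y$ is a positive multiple of $\tilde y\circ\phi$. So $\tilde\Pi^{-1}\circ\Pi$ extends $\phi$ locally, and it pulls $\tilde\zeta$ back to $\zeta$.

The Taylor series of this extension along the boundary does not depend on the choices. Indeed, replacing $\tilde x$ by $k(\tilde x)$ replaces both $\zeta$ and $\tilde\zeta$ according to the same formal rule
$$\zeta\longmapsto\sum_\gamma\partial^\gamma k(\operatorname{Re}\zeta)\,(i\operatorname{Im}\zeta)^\gamma/\gamma! .$$
For $q=2$, these Taylor series therefore also commute with the flips.

Borel's lemma gives a diffeomorphism $\Phi_0$ between neighbourhoods of the boundaries with these Taylor series. In particular, $\tilde\varepsilon\circ\Phi_0$ is comparable to $\varepsilon$.

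In the rescaled charts of Proposition 3.1, the functions $(\zeta-x_0)/\varepsilon_0$ are uniformly nondegenerate coordinates, holomorphic up to flat errors. The same is true on $\tilde Z$. Since $\tilde\zeta\circ\Phi_0-\zeta$ is flat, $d\Phi_0$ is complex linear up to a flat error.

**Step 2: an algebra homomorphism.** Let $\kappa$ be a cutoff supported in a thin collar of $\overline Z$ and equal to one near the boundary. For $h\in\mathcal A(\tilde Z)$, the form $\bar\partial(\kappa\,h\circ\Phi_0)$ is flat. By Lemma 4.1 it equals $\bar\partial v$ for a flat section $v$ of $\mathcal O(kA)$.

Put $Th=\kappa\,h\circ\Phi_0-v$. This function is meromorphic, with poles only on $A$. A pole of order $j\ge1$ would give a nonzero holomorphic section of $\mathcal O(jA)|_A$, which has negative degree. Thus $Th\in\mathcal A(Z)$. Near the boundary, for all $j,N,N'$,
$$|\partial^j(Th-h\circ\Phi_0)|\le C_{j,N,N'}\,\|h\|_N\,\varepsilon^{N'} . \tag{5.1}$$

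By the maximum principle, $Th$ is the only holomorphic function that differs from $h\circ\Phi_0$ by a flat function. Hence $T:\mathcal A(\tilde Z)\to\mathcal A(Z)$ is a unital algebra homomorphism.

**Step 3: $T$ comes from a map of points.** Let $p\in Z$ with $\varepsilon_0=\varepsilon(p)$ small, and put $p_0=\Phi_0(p)$. Let $z=(z_1,z_2)$ be the uniform chart of $\tilde Z$ centred at $p_0$. In this step $\mathcal L$ and $P$ refer to $\tilde Z$, and constants do not depend on $p$.

We claim that there is a point $p'$ with $|z(p')|=O(\varepsilon_0^\infty)$ and
$$Tf(p)=f(p')\qquad\text{for all }f\in\mathcal A(\tilde Z). \tag{5.2}$$

*Global functions giving coordinates.* Let $\kappa_0$ be a cutoff in $\mathbb B_1$ equal to one on $\mathbb B_{1/2}$. For a fixed large $N_0$, the weight $\varphi=6\kappa_0\log|z|+N_0P$ is plurisubharmonic. Use (H) to solve $\bar\partial v_j=z_j\bar\partial\kappa_0$, and set $h_j=\kappa_0z_j-v_j$.

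Integrability of $|v_j|^2|z|^{-6}$ forces $v_j$ to vanish to second order at $p_0$. The weights vary by bounded factors on the support of $\bar\partial\kappa_0$. So (H) and (4.1) show that $h=(h_1,h_2)$ satisfies, for a fixed $N_1$,
$$h(p_0)=0,\qquad dh(p_0)=dz,\qquad|h|\le C(\varepsilon_0/\tilde\varepsilon)^{N_1}.$$
By the Cauchy estimates, $h$ is 2-bi-Lipschitz on a ball $\mathbb B_\delta$ of fixed radius.

By (5.1), $Th(p)=O(\varepsilon_0^\infty)$. So there is a unique $p'\in\mathbb B_\delta$ with $h(p')=Th(p)$, and $|z(p')|=O(\varepsilon_0^\infty)$. Put $G=h-h(p')$. Then $TG_1(p)=TG_2(p)=0$.

*A function vanishing at the other zeros of $G$.* Let $\kappa_1$ be a cutoff in $\mathbb B_\delta$ equal to one on $\mathbb B_{\delta/2}$. On the support of $\bar\partial\kappa_1$, $|G|$ is uniformly bounded below. By (H) with weight $6\log|G|$, there is $v$ with
$$\bar\partial v=\bar\partial\kappa_1,\qquad\int|v|_{\mathcal L}^2|G|^{-6}\le C .$$
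The holomorphic function $s=\kappa_1-v$ has $s(p')=1$. By (4.1) and the bound on $h$, we have $\|s\|_{N_2}\le C$ for a fixed $N_2$. Now (5.1) and the Cauchy estimates give
$$Ts(p)=s(p_0)+O(\varepsilon_0^\infty)=1+O(\varepsilon_0^\infty).$$
So $Ts(p)\ne0$ whenever $\varepsilon_0$ is below a fixed threshold.

*Division.* Let $f\in\mathcal A(\tilde Z)$ vanish at $p'$. For $N$ large, depending on $f$,
$$\int|sf^2|_{\mathcal L}^2\,|G|^{-6}e^{-NP}<\infty .$$
Outside $\mathbb B_\delta$ this holds because $s=-v$. Inside, the integrand is $O(|z-z(p')|^{-2})$, which is integrable.

By (S), $sf^2=G_1f_1+G_2f_2$ with $f_j\in\mathcal A(\tilde Z)$. Apply $T$ and evaluate at $p$. This gives $Ts(p)\,Tf(p)^2=0$, so $Tf(p)=0$. Since $T1=1$, (5.2) follows.

**Step 4: the biholomorphism.** Put $\Phi(p)=p'$. For $p_1$ near $p$, the point $\Phi(p_1)$ lies in the ball $\mathbb B_\delta$ used for $p$, and (5.2) gives $h(\Phi(p_1))=Th(p_1)$. So $\Phi=h^{-1}\circ Th$ near $p$.

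Thus $\Phi$ is holomorphic, and by (5.1) it differs from $\Phi_0$ by a flat error. It is therefore a diffeomorphism between neighbourhoods of the boundaries, with boundary value induced by $\phi$.

By Hartogs' theorem on normal Stein surfaces, $\Phi$ extends to a holomorphic map from $Z_0$ to the ambient space of $\tilde Z_0$. Its image lies in $\tilde Z_0$ by the identity theorem. The same applies to $\Phi^{-1}$, and the two extensions are mutually inverse, again by the identity theorem. By Lemma 3.2 and uniqueness of minimal resolutions, this isomorphism lifts to a biholomorphism $Z\to\tilde Z$. ∎

## 6. Proofs of Theorems A and C

Let $\Phi$ be given by Theorem E, with $\phi$ satisfying (2.2). Fix $x\in M$. Project the holomorphic disc $\Phi(\overline Z_x)$ to $\tilde M$, and lift the result to a map $D_x$ into the universal cover.

By (3.2), the Jacobian of $D_x$ is nonnegative, and it is positive somewhere unless $D_x$ is constant. Counting preimages of a regular value gives:

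$(*)$ *If $D_x$ is not constant, its boundary curve has winding number at least $1$ around some point $y$ not on that curve.*

Let $c$ be the corresponding lift of $\phi(S_x)$. It satisfies the hypothesis of Lemma 2.2 with $d=1$.

If every $D_x$ is constant, then $\phi$ maps fibres to fibres and covers a diffeomorphism $\psi$. Differentiating $\pi\circ\phi=\psi\circ\pi$ along $F$ gives $\phi(v)=d\psi(v)/|d\psi(v)|$. So $\psi$ maps trajectories to trajectories.

If both thermostats have degree $\le1$, then $\Phi$ maps zero section to zero section by Lemma 3.2. It does so holomorphically, which gives a conformal map $M\to\tilde M$. This map equals $\psi$ when the fibres are preserved.

When $\phi$ is homotopic to the identity, these maps of $M$ induce the trivial outer automorphism of $\pi_1(M)$. They are then isotopic to the identity.

Finally, recall how geodesic curvature changes under $g\mapsto e^{2f}g$:
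$$\lambda\longmapsto e^{-f}(\lambda-Hf),\qquad -Hf(x,v)=\star df(v). \tag{6.1}$$

### Proof of Theorem A

Use type $q=2$. The projection of $c$ is the boundary curve of $D_x$ traversed twice. If $D_x$ were not constant, $(*)$ would give a point with winding number $n\ge2$. This contradicts Lemma 2.2. So every $D_x$ is constant, which proves the first statement.

For Gaussian thermostats $\psi$ is conformal, and (6.1) gives $\psi^*\tilde\theta=\theta+\star df$. ∎

### Proof of Theorem C

Use type $q=1$. Part 1 was proved above.

Let $(\alpha,\beta,\nu)$ be the coframe dual to $(X,H,V)$. Then $d\alpha=\nu\wedge\beta$ and $d\nu=-\pi^*(K\,dA)$, where $K$ is the Gaussian curvature. For a magnetic system,
$$\omega=i_F(\alpha\wedge\beta\wedge\nu)=-d\alpha+\pi^*(\lambda\,dA)=\beta\wedge(\nu-\lambda\alpha)$$
is closed, with kernel $\mathbb RF$.

Here $\mathcal J=F^2+K-H\lambda+\lambda^2$. Integrate $\mathcal Jm/m<0$ against the invariant volume, and use $\int F^2m/m=\int(Fm/m)^2\ge0$. This gives $\int_M\lambda^2dA<2\pi|\chi|$, where $\chi=\chi(M)$. By Cauchy–Schwarz,
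$$\mathfrak b^2<2\pi|\chi| . \tag{6.2}$$

As in [EC, §4.2], write $\lambda\,dA=\frac B{2\pi\chi}K\,dA+d\eta$. Then $\tau=-\alpha-\frac B{2\pi\chi}\nu+\pi^*\eta$ is a primitive of $\omega$, and
$$\int_{S_x}\tau=-\frac B\chi,\qquad\int_{SM}\tau\wedge\omega=-2\pi\operatorname{Area}\cdot\Big(1-\frac{\mathfrak b^2}{2\pi|\chi|}\Big). \tag{6.3}$$
Neither integral depends on the primitive. For the first, this is because the fibre is torsion in $H_1(SM)$.

*Part 2.* The condition $\mathfrak b=\tilde{\mathfrak b}$ is clearly necessary. Assume that it holds.

The form $\phi^*\tilde\omega$ is $\omega$ times a positive first integral, which is constant by transitivity. After scaling the second system, $\phi^*\tilde\omega=\omega$. By (6.2) and (6.3) the areas agree. Hence $B=\tilde B$, and for every $y$
$$\int_c\tilde\tau=\int_{S_y}\tilde\tau . \tag{6.4}$$

Suppose $D_x$ is not constant, and take $y$ from $(*)$. By Lemma 2.2, $n=1$ and $c$ meets no orbit through $S_y$. The proof of that lemma also shows that fibres embed in the orbit space of the lifted flow. The same is then true of $c$, which is the image of a fibre under an orbit equivalence.

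So $c$ and $S_y$ project to disjoint, embedded, homologous, essential circles in the orbit annulus. They bound a compact annulus, on which $\tilde\omega$ induces an area form. Lift this annulus to a section of the $\mathbb R$-bundle of orbits, with boundary $c$ and $S_y$. By Stokes' theorem and (6.4), its area is zero. This is a contradiction.

Hence the fibres are preserved, and $\psi$ is conformal and preserves trajectories. Both curvature functions have degree zero, so (6.1) forces $df=0$.

*The deformation.* The quasilinear wave equation
$$\partial_t^2e^{2\sigma}=2(\Delta_g\sigma-K_g),\qquad\sigma|_{t=0}=0,\qquad\partial_t\sigma|_{t=0}=\lambda,$$
with $\Delta_g=\operatorname{div}\operatorname{grad}$, has a smooth solution on $M$ for small $|t|$. It is the $SU(\infty)$ Toda equation of Einstein–Weyl geometry [Wa].

Put $g_t=e^{2\sigma}g$ and $\lambda_t=\partial_t\sigma$. Then $\partial_t\alpha_t=\lambda_t\alpha_t$ and $\partial_t(\lambda_t\,dA_t)=-K_t\,dA_t$. Therefore
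$$\partial_t\omega_t=d(\nu_t-\lambda_t\alpha_t)=d\,i_{H_t}\omega_t .$$
By Cartan's formula, the isotopy generated by $-H_t$ pulls $\omega_t$ back to $\omega_0$. It thus consists of smooth orbit equivalences, and each $(g_t,\lambda_t)$ is Anosov.

Finally, $B'=2\pi|\chi|$ and $\operatorname{Area}'=2B$. So by (6.2),
$$\mathfrak b'=\frac{2\pi|\chi|-\mathfrak b^2}{\sqrt{\operatorname{Area}}}>0 .\qquad∎$$

## 7. Proof of Theorem D

Use type $q=1$, so that $w=\mu$ and $A=\{\mu=0\}$. Let $\gamma$ be the $(0,1)$-form with $\gamma(F_\varepsilon)=1$ and $\gamma(V+i\partial_\varepsilon)=0$. It is smooth on $Z$, since $\gamma(\Xi)=e^\sigma\mu$.

On the pullback $\mathcal E$ of $E$, put $\bar\partial_{\mathcal E}=\nabla^{0,1}+\Psi\gamma$. In a pulled-back frame, its coefficient on $\partial_{\bar\mu}$ vanishes and its coefficient on $\Xi$ is a polynomial in $\mu$. So it is integrable. The rescaling in Proposition 3.1 shows that it satisfies the hypothesis of Lemma 4.1, for any Hermitian metric on $E$.

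Let $f_\varepsilon=\sum_je^{-j\varepsilon}f_j$, a Laurent polynomial in $\mu$. A local holomorphic defining function of $A$ is $\mu$ times a nonvanishing smooth function. So for $k\ge\deg f$, the form $f_\varepsilon\gamma$ is smooth with values in $\mathcal E(kA)$. It is $\bar\partial_{\mathcal E}$-closed, because its only coefficient is holomorphic in $\mu$.

By Borel's lemma, choose a smooth section $U$, supported near $\partial\overline Z$, with Taylor series $e^{i\varepsilon V}u$. Applying $e^{i\varepsilon V}$ formally to $(\nabla_F+\Psi)u=f$ shows that $f_\varepsilon\gamma-\bar\partial_{\mathcal E}U$ is flat. For large $k$, Lemma 4.1 gives a flat section $v$ of $\mathcal E(kA)$ with
$$\bar\partial_{\mathcal E}(U+v)=f_\varepsilon\gamma .$$

Since $\gamma$ vanishes on the fibres, $\mu^k(U+v)$ is holomorphic on each fibre disc. Its boundary value is $e^{ik\vartheta}u$. Hence $u_j=0$ for $j<-k$. Applying this to the complex conjugate equation bounds the positive modes too.

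In the scalar case, suppose the lowest nonzero mode is $u_{-j}$ with $j\ge\max(n,1)$. The equation in mode $-j-1$ reads
$$\big(\tfrac12(X+iH)-ij\lambda_{-1}+\mathsf a_{-1}\big)u_{-j}=0 .$$
This is a Cauchy–Riemann equation for a section of $(TM)^{\otimes j}$, which has negative degree. So $u_{-j}=0$, a contradiction. The highest mode is handled by conjugation. ∎

## 8. Proof of Corollary B

We use two results from [GLR] on smooth transitive Anosov flows in dimension three.

- If an orbit equivalence matches the stable and unstable multipliers of all periodic orbits, it can be adjusted along orbits to be smooth (§1 and the appendix there, following de la Llave and Pollicott).
- If two such flows are topologically conjugate, then they are smoothly conjugate, or the conjugacy exchanges the forward and backward SRB measures, or one of the four strong stable and unstable distributions is $C^1$ (the main theorem of §2.2 there and the sentence following it).

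*Part 1.* By (F1) there is an orbit equivalence homotopic to the identity. By reversibility, the stable multiplier of a closed geodesic is the reciprocal of the unstable multiplier of its reverse. So all multipliers match, and Theorem A applies.

*Part 2.* By (F1) and Livšic's theorem, the flows are conjugate.

Suppose a strong distribution of one flow is $C^1$. By reversibility, both of its strong distributions are. Let $\tau$ be the $C^1$ invariant 1-form that annihilates them and has $\tau(F)=1$. The measure $|\tau\wedge d\tau|$ is invariant and absolutely continuous, so it vanishes. Since $i_Fd\tau=0$, we get $d\tau=0$. But $\tau$ has positive integral over both a closed orbit and its reverse, and these have opposite homology classes. This excludes the third alternative.

If the flows are smoothly conjugate, Theorem A identifies their trajectories and gives $\psi^*\tilde g=e^{2f}g$. Corresponding closed orbits have equal length, so $e^f-1$ integrates to zero over each of them. The smooth Livšic theorem [LMM] gives $Fu=e^f-1$ with $u$ smooth. By Theorem D, $u$ has degree zero. Then $Fu$ has no zeroth mode, so $f=0$.

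Finally, suppose two thermostats share the spectrum of a third and neither is isometric to it. Both conjugacies then exchange the SRB measures, so the resulting conjugacy between the two preserves them. The two SRB measures of a dissipative flow are distinct. Hence these two thermostats are isometric. ∎

**What remains open.** I do not know whether the exchange of SRB measures in Corollary B can occur for Gaussian thermostats. I have also not proved that the values of $\mathfrak b$ in a smooth orbit equivalence class of magnetic systems form an interval. Theorem C shows that they form an open set, which parametrizes the class up to scaling and isotopy.
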